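# Flow sparsifiers of bounded size, and the limits of contraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every network with $k$ terminals has a flow sparsifier of quality $1+\varepsilon$ whose size is bounded by an explicit function of $k$ and $\varepsilon$. This answers a question of Andoni, Gupta and Krauthgamer, and was previously known only for $k\le5$. In contrast, sparsifiers obtained by contraction need quality $\Omega(\sqrt{\log k/\log\log k})$, however large a function of $k$ is allowed as their size. For six terminals they cannot beat $6/5$, while for five terminals they can be exact. The lower-bound method also shows that the integrality gap of the metric relaxation of 0-Extension is $\Theta(\log k/\log\log k)$.

## 1. Introduction

A *network* $G=(V,c,T)$ is a finite undirected graph with capacities $c\ge0$ and a set $T\subseteq V$ of $k$ terminals. Put $K=\binom k2$. Let $P(G)\subseteq\mathbb R_+^K$ be the set of demands between terminals that can be routed fractionally within the capacities. A network $H$ with the same terminals is a *flow sparsifier of quality $q$* if
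$$P(G)\subseteq P(H)\subseteq qP(G).$$
Its *size* is its number of vertices.

A *contraction* of $G$ is obtained by partitioning $V$, with distinct terminals in distinct classes, merging each class, and adding parallel capacities. A *convex combination* of contractions is obtained by scaling their capacities by weights that sum to one and gluing them along $T$.

### Previous results

**General sparsifiers.** Leighton and Moitra [LM] obtained quality $O(\log k/\log\log k)$ using convex combinations of contractions onto $T$. Chuzhoy [Chu] obtained constant quality, with size depending on the capacities.

Andoni, Gupta and Krauthgamer [AGK] asked whether quality $1+\varepsilon$, or even $O(1)$, is possible with size $f(k,\varepsilon)$. They proved this for quasi-bipartite networks.

Exact sparsifiers of bounded size exist for $k\le4$. Krauthgamer and Mosenzon [KM] showed that they do not exist for $k\ge6$.

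**Contractions.** Chen and Tan [CT1] proved two results.

- For $k=5$, contractions achieve quality $1+\varepsilon$ with size $2^{\mathrm{poly}(1/\varepsilon)}$.
- For $k=6$, contractions of bounded size cannot achieve quality below $1+10^{-18}$.

They noted in [CT2] that contractions of constant quality and size $f(k)$ might still exist. Chen, Tan and Yang [CTY] proved a lower bound of about $(\log k)^{0.301}$, also for convex combinations, but only for size bounds of the form $k^{1+o(1)}$.

**0-Extension.** Contractions onto $T$ are governed by the integrality gap of the metric relaxation of 0-Extension. This gap is $O(\log k/\log\log k)$ [FHRT]. The exponent of $\log k$ in the lower bound was raised from $1/2$ [CKR] to $2/3$ [ST]. Chen and Zhu [CZ] recently raised it to $1-\varepsilon$ for every fixed $\varepsilon>0$.

### New results

**Theorem 1.** For every $k\ge2$ and $\varepsilon\in(0,1)$, every $k$-terminal network has a flow sparsifier of quality $1+\varepsilon$ and size at most
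$$2^{(C/\varepsilon)^{k^2/2}},$$
where $C$ is an absolute constant.

**Theorem 2.** Let $n,m\ge1$ be integers, and let $\gamma_n=\mathbb E|\xi_1+\dots+\xi_n|$ for independent uniform signs $\xi_i$. Suppose that
$$k\ge 2nm^{n-1}\qquad\text{and}\qquad 1\le q<\frac{\gamma_n(m+1)}{\gamma_n+m}.$$
Then for every $N$ there are a $k$-terminal network $G$ and a demand $D\notin qP(G)$ that is routable in every contraction of $G$ with at most $N$ vertices.

Consequently, for any size bound $f(k)$, contractions and their convex combinations have worst-case quality at least $6/5$ when $k=6$, and $\Omega(\sqrt{\log k/\log\log k})$ in general.

**Theorem 3.** Every five-terminal network has a contraction of quality exactly $1$ with at most $2^{15}5^{10}$ vertices.

**Theorem 4.** The integrality gap of the metric relaxation of 0-Extension with $k$ terminals is $\Theta(\log k/\log\log k)$. The same holds for the optimal worst-case quality of convex combinations of contractions onto $T$.

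Theorems 1 and 2 are the main results. Theorem 3 is a short consequence of a theorem of Karzanov, and settles the case left between $k\le4$ and [KM]. In Theorem 4 only the lower bound is new. It does not cover the stronger earthmover relaxation treated in [CZ].

### Method and sources of ideas

For Theorem 1 we replace each vertex by a probability distribution and each edge by a coupling, as in the earthmover relaxation [CKNZ]. The couplings need not come from a single random partition, which is why Theorem 2 does not apply to them. The distributions are built by smoothing and interpolation, a technique from the theory of Lipschitz-free spaces [GK, PS]. We combine finitely many dual solutions by a product construction, following [HKNR, AGK].

For Theorems 2 and 4 we use very fine grids in $\ell_\infty^n$. A partition into boundedly many classes converges to a finite-valued map of bounded variation, and the derivative of such a map has rank one. The comparison of diagonal and axis directions in Theorem 2 resembles metric cotype [MN]. Theorem 4 uses a form of Grothendieck's inequality.

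## 2. Duality

Metrics may assign distance zero to distinct points. For a metric $d$ on $V$ and a demand $D$, write
$$c(d)=\sum_{uv}c(uv)\,d(u,v),\qquad \langle D,d\rangle=\sum_{st}D(st)\,d(s,t),$$
with sums over unordered pairs. We use two standard forms of multicommodity flow duality [Sch, Ch. 70]. First,
$$D\in P(G)\iff \langle D,d\rangle\le c(d)\ \text{ for every metric $d$ on }V. \tag{1}$$
Second, for connected $G$ and $w\in\mathbb R_+^K$,
$$\max_{D\in P(G)}\langle D,w\rangle=\min\{c(d): d\text{ a metric on }V,\ d(s,t)\ge w(st)\text{ for all terminal pairs}\}. \tag{2}$$

For finitely supported probability measures $\mu,\mu'$ on a metric space $(Z,\delta)$, let $W_\delta(\mu,\mu')$ be the minimum of $\mathbb E\,\delta(A,B)$ over all couplings $A\sim\mu$, $B\sim\mu'$. By Kantorovich duality, this equals the supremum of $\mathbb E_\mu f-\mathbb E_{\mu'}f$ over 1-Lipschitz functions $f:Z\to\mathbb R$.

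## 3. Proof of Theorem 1

### 3.1 Fractional contractions

**Lemma 5.** Let $(\mu_v)_{v\in V}$ be probability measures on a finite set $Z$. Suppose that the measures $\mu_t$, $t\in T$, are point masses at distinct points, which we identify with the terminals. For each edge $uv$, let $\pi_{uv}$ be a coupling of $\mu_u$ and $\mu_v$. Define a network $H$ on $Z$ by
$$c_H(ab)=\sum_{uv}c(uv)\big(\pi_{uv}(a,b)+\pi_{uv}(b,a)\big)\qquad(a\ne b).$$
Then $P(G)\subseteq P(H)$. Moreover, $c_H(\delta)=\sum_{uv}c(uv)\,\mathbb E_{\pi_{uv}}\delta$ for every metric $\delta$ on $Z$.

*Proof.* The formula for $c_H(\delta)$ is immediate.

Write $\pi_{vu}$ for the transpose of $\pi_{uv}$. Consider a path $v_0,\dots,v_r$ between two terminals. Consecutive couplings along the path have matching marginals. Hence there is a Markov chain $A_0,\dots,A_r$ with $(A_{i-1},A_i)\sim\pi_{v_{i-1}v_i}$. It is a random walk in $Z$ between the same two terminals.

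Given a feasible multiflow in $G$, distribute the flow of each path according to the law of its random walk. If $uv$ carried load $\ell(uv)\le c(uv)$, then the resulting load on $ab$ is
$$\sum_{uv}\ell(uv)\big(\pi_{uv}(a,b)+\pi_{uv}(b,a)\big)\le c_H(ab).\qquad\square$$

### 3.2 Rounding to a lattice

**Lemma 6.** Let $R$ be a positive integer and let $U$ be uniform on $[0,R)^k$. For $x\in\mathbb R^k$, let $\lambda_x$ be the law of $\lfloor x+U\rfloor\in\mathbb Z^k$. Then
$$W_{\|\cdot\|_\infty}(\lambda_x,\lambda_y)\le(1+2k^2/R)\,\|x-y\|_\infty .$$

*Proof.* Let $f:\mathbb Z^k\to\mathbb R$ be 1-Lipschitz for $\|\cdot\|_\infty$. It suffices to bound the Lipschitz constant of $F(x)=\mathbb Ef(\lfloor x+U\rfloor)$.

Write $U=U_0+U_1$, where $U_0$ and $U_1$ are independent and uniform on $\{0,\dots,R-1\}^k$ and $[0,1)^k$. The function $g(z)=\mathbb Ef(z+U_0)$ is 1-Lipschitz.

Put $\Delta_ig(z)=g(z+e_i)-g(z)$. We have $|\Delta_if|\le1$, and a unit coordinate shift changes the law of $U_0$ by $1/R$ in total variation. Therefore
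$$|\Delta_ig(z)-\Delta_ig(z')|\le 2\|z-z'\|_1/R. \tag{3}$$

The function $F(x)=\mathbb Eg(\lfloor x+U_1\rfloor)$ is the continuous, piecewise multilinear interpolation of $g$. Inside a unit lattice cube $Q$, the derivative $\partial_iF(x)$ is a convex combination of the increments $\Delta_ig$ along the edges of $Q$ parallel to $e_i$.

Fix $v\in\{\pm1\}^k$ and take the opposite corners $a$ and $a+v$ of $Q$. A shortest edge path between them uses one edge in each direction. Thus
$$g(a+v)-g(a)=\sum_i v_i\,\Delta_ig(z_i)$$
for certain corners $z_i$ of $Q$. The left side is at most $1$, and (3) gives $|\partial_iF(x)-\Delta_ig(z_i)|\le 2k/R$. So $\langle\nabla F(x),v\rangle\le1+2k^2/R$. Since $v$ was arbitrary, $\|\nabla F(x)\|_1\le1+2k^2/R$. ∎

### 3.3 Preserving one metric

**Lemma 7.** Let $d$ be a metric on $V$ and let $0<\eta<1$. There are a finite metric space $(Z,\delta)$ with $\log|Z|=O(k^3\log(k/\eta))$ and probability measures $(\mu_v)_{v\in V}$ on $Z$ such that:

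1. for each terminal $t$, $\mu_t$ is a point mass at some $z_t$;
2. $\delta(z_s,z_t)\ge(1-\eta)d(s,t)$ for all $s,t\in T$;
3. $W_\delta(\mu_u,\mu_v)\le(1+\eta)d(u,v)$ for all $u,v\in V$.

*Proof.* If all terminal distances vanish, take a single point. Otherwise put $\beta=\eta/(4k)$ and $R=\lceil2k^2/\eta\rceil$. For a subset $A$ of the line, $|A|$ denotes its Lebesgue measure.

*Step 1: separate the scales.* Take the union of the intervals $[\beta d(s,t),d(s,t)]$ over all terminal pairs with $d(s,t)>0$. Let $I_j=[a_j,b_j]$ be its connected components. There are at most $K$ components, and measuring lengths on a logarithmic scale gives
$$\prod_j b_j/a_j\le\beta^{-K}. \tag{4}$$
For each $j$ and $t\in T$, define
$$A_{j,t}=[0,b_j]\setminus\bigcup_{s\in T}[d(s,t)-a_j,\ d(s,t)+a_j],\qquad x^j_t(v)=\big|A_{j,t}\cap[0,d(v,t)]\big|.$$
This gives vectors $x^j(v)\in[0,b_j]^T$. We claim that
$$\sum_j\|x^j(u)-x^j(v)\|_\infty\le d(u,v). \tag{5}$$

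For $r\in[0,1]$, put $y_t(r)=(1-r)d(u,t)+r\,d(v,t)$. The inequalities
$$|y_t(r)-d(s,t)|\le y_s(r)\qquad(s,t\in T)$$
hold at $r=0$ and $r=1$, and hence for all $r$ by convexity. If $y_t(r)\in A_{j,t}$, they give $y_s(r)>a_j$ for every $s$. Also $y_t(r)\le b_j$, so $\min_sy_s(r)\in I_j$.

Let $\ell_j=|\{r:\min_sy_s(r)\in I_j\}|$. Then
$$|x^j_t(u)-x^j_t(v)|=|d(u,t)-d(v,t)|\cdot|\{r:y_t(r)\in A_{j,t}\}|\le\ell_j\,d(u,v).$$
The intervals $I_j$ are disjoint, so $\sum_j\ell_j\le1$. This proves (5).

*Step 2: round.* Put $h_j=a_j/R$ and
$$X^j(v)=h_j\big\lfloor x^j(v)/h_j+U\big\rfloor,$$
with $U$ as in Lemma 6. We always have $\|X^j(v)-x^j(v)\|_\infty\le a_j$. All values of $X^j$ lie in the grid $(h_j\mathbb Z\cap[0,b_j+a_j])^T$, which has at most $(3Rb_j/a_j)^k$ points.

*Step 3: make the terminals deterministic.* For $r\ge0$, put
$$\chi_{j,t}(r)=\Big|[0,r]\setminus\bigcup_{s\in T}[x^j_t(s)-a_j,\ x^j_t(s)+a_j]\Big|,\qquad Y^j_t(v)=\chi_{j,t}(X^j_t(v)).$$
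The function $\chi_{j,t}$ is 1-Lipschitz and is constant on each removed interval. Hence, for a terminal $s$, the value $Y^j_t(s)=\chi_{j,t}(x^j_t(s))$ is deterministic.

Let $Z_j$ be the image of the $j$th grid under $(\chi_{j,t})_{t\in T}$. Define
$$Z=\prod_jZ_j,\qquad \delta(z,z')=\sum_j\|z^j-z'^j\|_\infty,$$
and let $\mu_v$ be the product of the laws of the $Y^j(v)$. Property 1 holds. By (4), $|Z|\le(3R/\beta)^{kK}$, which is the required size bound.

Using product couplings, Lemma 6 and (5), we obtain property 3:
$$W_\delta(\mu_u,\mu_v)\le(1+\eta)\sum_j\|x^j(u)-x^j(v)\|_\infty\le(1+\eta)d(u,v).$$

For property 2, suppose $d(s,t)>0$ and choose $j$ with $[\beta d(s,t),d(s,t)]\subseteq I_j$. Then $Y^j_t(t)=0$. Steps 1 and 3 each remove length at most $2ka_j$, and $a_j\le\beta d(s,t)$. Therefore
$$Y^j_t(s)\ge d(s,t)-4ka_j\ge(1-\eta)d(s,t).\qquad\square$$

### 3.4 Preserving all demands

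Connected components can be treated separately, so assume that $G$ is connected by edges of positive capacity. Put $\eta=\varepsilon/6$. The formula
$$\|w\|_G=\max_{D\in P(G)}\langle D,|w|\rangle,$$
with the absolute value taken coordinatewise, defines a norm on $\mathbb R^K$. By the volume argument, the set $S=\{w\ge0:\|w\|_G=1\}$ has an $\eta$-net $\mathcal W\subseteq S$ in this norm with $|\mathcal W|\le(3/\eta)^K$.

For each $w\in\mathcal W$, (2) provides a metric $d_w$ with $c(d_w)=1$ and $d_w\ge w$ on terminal pairs. Apply Lemma 7 to $d_w$ to obtain $(Z_w,\delta_w)$ and measures $\mu^w_v$. For each edge $uv$, choose an optimal coupling $\pi^w_{uv}$.

Fix any map $r:V\to T$ that is the identity on $T$. On the set
$$Z=T\times\prod_{w\in\mathcal W}Z_w,$$
let $\mu_v$ be the product of the point mass at $r(v)$ and the measures $\mu^w_v$. Let $\pi_{uv}$ be the corresponding product of couplings. The first factor keeps the terminals distinct. Lemma 5 gives a network $H$ with $P(G)\subseteq P(H)$.

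Regard $\delta_w$ as a metric on $Z$ through the projection onto $Z_w$. Lemmas 5 and 7 give $c_H(\delta_w)\le(1+\eta)c(d_w)=1+\eta$. So by (1), for $D\in P(H)$ and $w\in\mathcal W$,
$$(1-\eta)\langle D,w\rangle\le\langle D,\delta_w\rangle\le1+\eta.$$

Let $M=\max\{\langle D,w\rangle:D\in P(H),\ w\in S\}$, which is finite. Approximating a maximizing $w$ by a net point gives $M\le\frac{1+\eta}{1-\eta}+\eta M$. Thus
$$M\le\frac{1+\eta}{(1-\eta)^2}\le1+\varepsilon.$$
For every metric $d$ on $V$ and every $D\in P(H)$, we now have
$$\langle D,d\rangle\le M\,\|d|_T\|_G\le(1+\varepsilon)c(d).$$
By (1), $P(H)\subseteq(1+\varepsilon)P(G)$.

Finally, since $k^2/2=K+k/2$,
$$\log_2|Z|\le O\big(k^3\log(k/\varepsilon)\big)\,(18/\varepsilon)^K\le(C/\varepsilon)^{k^2/2}.$$
This proves Theorem 1. ∎

## 4. Limits of partitions of fine grids

We use three standard facts about functions of bounded variation (BV) on a bounded open set $\Omega$ [AFP, Ch. 3].

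- A sequence bounded in $BV(\Omega')$ for every open $\Omega'\Subset\Omega$ has a subsequence converging in $L^1_{\rm loc}$. Total variation is lower semicontinuous under this convergence.
- A Lipschitz function of a BV map is BV.
- For real $g\in BV(\Omega)$, the coarea formula holds: $|\nabla g|(\Omega)=\int_{\mathbb R}|\nabla\mathbf 1_{\{g>s\}}|(\Omega)\,ds$.

For a mesh $h>0$ and $x\in\mathbb R^n$, write $[x]=h\lfloor x/h\rfloor$. We extend a function $u_h$ on $h\mathbb Z^n$ to $\mathbb R^n$ by setting $u_h(x)=u_h([x])$.

**Lemma 8.** Let $\Omega\subset\mathbb R^n$ be an open cube and $E$ a finite-dimensional normed space. Along a sequence $h\to0$, let $u_h:h\mathbb Z^n\to E$ be uniformly bounded maps, each with at most $N$ values. Suppose that
$$\sup_{h,i}\ \frac1h\int_\Omega\|u_h(x+he_i)-u_h(x)\|\,dx<\infty. \tag{6}$$
Then a subsequence converges in $L^1(\Omega)$ to some $u\in BV(\Omega;E)$. There are a finite positive measure $\sigma$ and measurable unit vector fields $a:\Omega\to E$ and $\nu:\Omega\to\mathbb R^n$ such that the distributional derivatives of $u$ satisfy
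$$\partial_wu=a\,\langle\nu,w\rangle\,\sigma\qquad\text{for all }w\in\mathbb R^n. \tag{7}$$
Along this subsequence, for every $w$ and every bounded continuous $\varphi\ge0$,
$$\int_\Omega\varphi\,|\langle\nu,w\rangle|\,d\sigma\le\liminf_{h\to0}\frac1h\int_\Omega\varphi(x)\,\|u_h(x+hw)-u_h(x)\|\,dx. \tag{8}$$

*Proof.* Fix $\Omega'\Subset\Omega$. Since $u_h$ is constant on grid cells, the quantity in (6) bounds the variation $\|\partial_{e_i}u_h\|(\Omega')$ for small $h$. Compactness and uniform boundedness give a subsequence converging in $L^1(\Omega)$ and almost everywhere to some $u\in BV(\Omega;E)$. We may also assume that the lists of values of the $u_h$ converge. Then, outside a null set, $u$ takes finitely many distinct values $y_0,\dots,y_r$.

Set $g=j$ where $u=y_j$. This is a Lipschitz function of $u$, so it is BV. With $A_j=\{g\ge j\}$ we have $g=\sum_{j=1}^r\mathbf 1_{A_j}$. Put $\sigma_0=\sum_j|\nabla\mathbf 1_{A_j}|$. The coarea formula says that
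$$\sigma_0(\Omega)=|\nabla g|(\Omega)<\infty.$$

Write $\nabla\mathbf 1_{A_j}=\nu_j\sigma_0$. Then $\sum_j\|\nu_j\|_2=1$ holds $\sigma_0$-almost everywhere, and the last display forces $\|\sum_j\nu_j\|_2=1$ almost everywhere as well. This is equality in the Euclidean triangle inequality, so $\nu_j=\|\nu_j\|_2\,\nu$, where $\nu=\sum_j\nu_j$.

Since $u=y_0+\sum_j(y_j-y_{j-1})\mathbf 1_{A_j}$, we obtain
$$\partial_wu=a_0\langle\nu,w\rangle\sigma_0,\qquad a_0=\sum_j\|\nu_j\|_2\,(y_j-y_{j-1}).$$
Taking $\sigma=\|a_0\|\sigma_0$, and $a=a_0/\|a_0\|$ where $a_0\neq 0$, proves (7).

For (8), let $\zeta\in C_c^1(\Omega;E^*)$ satisfy $\|\zeta\|\le\varphi$ pointwise. Moving the difference quotient onto $\zeta$ shows that
$$\int\Big\langle\zeta(x),\frac{u_h(x+hw)-u_h(x)}h\Big\rangle dx\ \longrightarrow\ -\int\langle\partial_w\zeta,u\rangle\,dx=\int\langle\zeta,a\rangle\langle\nu,w\rangle\,d\sigma.$$
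Taking the supremum over $\zeta$ gives (8). ∎

**A convention for building networks.** Let $A,B$ be random vertices with finitely many possible values. To *add capacity $\tau$ between $A$ and $B$* means to add $\tau\Pr[\{A,B\}=\{a,b\}]$ to the capacity of each pair $ab$. This contributes $\tau\,\mathbb Ed(A,B)$ to $c(d)$.

In the networks below, the non-terminals are the finitely many points of $h\mathbb Z^n$ that occur as endpoints. Terminals are separate vertices. We extend a map on the vertices to the remaining lattice points using any one of its existing values.

## 5. Proof of Theorem 2

Write $\gamma=\gamma_n$, and let $\xi$ be uniform on $\{\pm1\}^n$. For every $\nu\in\mathbb R^n$,
$$\mathbb E|\langle\nu,\xi\rangle|\ge\frac\gamma n\|\nu\|_1. \tag{9}$$
Indeed, by symmetry we may assume $\nu\ge0$. The left side is then at least $\mathbb E[\langle\nu,\xi\rangle\operatorname{sgn}(\sum_j\xi_j)]$, and $\mathbb E[\xi_i\operatorname{sgn}(\sum_j\xi_j)]=\gamma/n$ for each $i$.

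### The network

Let $\Omega=(0,1)^n$ and $0<h\le\theta<1/2$. A *column in direction $i$* is a box whose $i$th side is $(0,1)$ and whose other sides have the form $(\frac{j-1}m,\frac jm)$ with $1\le j\le m$. There are $nm^{n-1}$ columns, where columns in different directions count as different even when $m=1$.

For a column $Q$ in direction $i$, create two terminals $t_Q^-$ and $t_Q^+$. Let $X_Q^-$ be uniform on $Q\cap\{x_i<\theta\}$, and put $X_Q^+=X_Q^-+(1-\theta)e_i$.

Let $X$ be uniform on $\Omega$ and $I$ uniform on $\{1,\dots,n\}$, with $X,I,\xi$ independent. Put $\tau=\gamma/(nm^{n-1})$. The network $G_h$ is obtained by adding:

- capacity $1/h$ between $[X]$ and $[X+h\xi]$;
- capacity $\theta/h$ between $[X]$ and $[X+he_I]$;
- capacity $\tau$ between $t_Q^\pm$ and $[X_Q^\pm]$, for each column and each sign.

The demand $D_0$ asks for $\tau$ units between $t_Q^-$ and $t_Q^+$, for every $Q$. Its total is $\gamma$. If $k>2nm^{n-1}$, we add isolated terminals.

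### The demand is hard to route in $G_h$

For a column $Q$ in direction $i$, place $t_Q^-$ and $t_Q^+$ on its central axis, with $i$th coordinates $-\frac1{2m}$ and $1+\frac1{2m}$. Let $d$ be the $\ell_\infty$ distance. Then
$$\langle D_0,d\rangle=\gamma\Big(1+\frac1m\Big),\qquad c(d)\le1+\theta+2\gamma\Big(\frac1{2m}+\theta+h\Big).$$
As $\theta,h\to0$, the ratio of the two right sides tends to $\gamma(m+1)/(\gamma+m)$, which exceeds $q$. We can therefore fix $\theta$ and $\alpha\in(0,1)$ such that $\alpha\langle D_0,d\rangle>q\,c(d)$ for all $h\le\theta$. By (1), the demand $D=\alpha D_0$ is not in $qP(G_h)$.

### Every small contraction routes the demand

We show that for small $h$, every contraction of $G_h$ with at most $N$ vertices routes $D$. Suppose not. By (1), along a sequence $h\to0$ there are such contractions $H_h$ and metrics $\delta_h$ on them with
$$\langle D_0,\delta_h\rangle=1,\qquad c_{H_h}(\delta_h)<\alpha.$$

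Each demand pair has distance at most $1/\tau$. Hence replacing $\delta_h$ by $\min(\delta_h,1/\tau)$ preserves both conditions. The map $z\mapsto\delta_h(z,\cdot)$ then embeds $H_h$ isometrically in $[0,1/\tau]^N\subset\ell_\infty^N$.

Composing with the contraction gives uniformly bounded maps $u_h:V(G_h)\to\ell_\infty^N$, each with at most $N$ values. They satisfy
$$\tau\sum_Q\|u_h(t_Q^+)-u_h(t_Q^-)\|=1 \tag{10}$$
and
$$\frac1h\mathbb E\|u_h(X+h\xi)-u_h(X)\|+\frac\theta h\mathbb E\|u_h(X+he_I)-u_h(X)\|+\tau\sum_{Q,\pm}\mathbb E\|u_h(t_Q^\pm)-u_h(X_Q^\pm)\|<\alpha.$$

The second term gives (6), so Lemma 8 applies. Pass to a further subsequence along which $u_h(t_Q^\pm)\to y_Q^\pm$ for every terminal. Using (8) for the first term and $L^1$ convergence for the third, we obtain
$$\int_\Omega\mathbb E|\langle\nu,\xi\rangle|\,d\sigma+\tau\sum_{Q,\pm}\mathbb E\|y_Q^\pm-u(X_Q^\pm)\|\le\alpha. \tag{11}$$

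For a column $Q$ in direction $i$,
$$\mathbb E\|u(X_Q^+)-u(X_Q^-)\|\le m^{n-1}\,\|\partial_{e_i}u\|(Q)=m^{n-1}\int_Q|\nu_i|\,d\sigma.$$
For smooth $u$ the inequality follows by integrating along lines parallel to $e_i$, since the cross-section of $Q$ has area $m^{1-n}$. It extends to BV maps by mollification. The equality is (7).

Columns in the same direction are disjoint. Summing and using (9) gives
$$\tau\sum_Q\mathbb E\|u(X_Q^+)-u(X_Q^-)\|\le\frac\gamma n\int_\Omega\|\nu\|_1\,d\sigma\le\int_\Omega\mathbb E|\langle\nu,\xi\rangle|\,d\sigma.$$
Insert this in (11) and use the triangle inequality. The result is
$$\tau\sum_Q\|y_Q^+-y_Q^-\|\le\alpha<1,$$
which contradicts the limit of (10). This proves the main assertion of Theorem 2.

### Consequences

The same demand $D$ is routable in all contractions with at most $N$ vertices. It is therefore routable in every convex combination of them.

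For $n=3$ and $m=1$ there are six terminals and $\gamma_3=3/2$. The bound is $6/5$.

For large $k$, take $m=n$, with $n$ maximal subject to $2n^n\le k$. Then $n=\Theta(\log k/\log\log k)$. Since $\gamma_n\le n$, the bound is at least $\gamma_n/2$. The sum $\sum_i\xi_i$ has second moment $n$ and fourth moment at most $3n^2$, so Hölder's inequality gives $\gamma_n\ge\sqrt{n/3}$. ∎

## 6. Proof of Theorem 3

For a map $\phi:V\to V(K_{2,3})$, put $d_\phi(u,v)=\operatorname{dist}_{K_{2,3}}(\phi(u),\phi(v))$. Cut metrics are special cases. We use two classical theorems; see [Sch, Ch. 72].

- **Papernov, Lomonosov, Seymour.** With at most four terminals, a demand is routable if and only if it satisfies the cut condition.
- **Karzanov [Kar].** With five terminals, $D$ is routable if and only if $\langle D,d_\phi\rangle\le c(d_\phi)$ for every $\phi:V\to V(K_{2,3})$.

For each of the 15 nontrivial bipartitions of $T$, choose a minimum cut. Up to automorphisms of $K_{2,3}$, there are 10 bijections $T\to V(K_{2,3})$. For each of them, choose an extension $\phi$ to $V$ that minimizes $c(d_\phi)$.

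Contract the common refinement of these 25 partitions. The resulting network $H$ has at most $2^{15}5^{10}$ vertices and keeps the terminals distinct. As for any contraction, $P(G)\subseteq P(H)$.

Let $D\in P(H)$. Each chosen metric descends to $H$ with the same cost. By (1) and minimality, $D$ satisfies the cut condition in $G$. For the same reason, it satisfies Karzanov's inequality for every $\phi$ that is injective on $T$.

Suppose that $\phi$ is not injective on $T$. In $G$, identify terminals with the same image, and discard the demands between identified terminals. The new instance has at most four terminals and satisfies the cut condition, so it is routable. The metric $d_\phi$ descends to this instance, and (1) gives $\langle D,d_\phi\rangle\le c(d_\phi)$.

Karzanov's theorem now gives $D\in P(G)$. ∎

## 7. Proof of Theorem 4

A *retraction* is a map $f:V\to T$ that fixes $T$. Given a metric $d$ on $T$, the 0-Extension problem asks to minimize $c(d_f)$ over retractions, where $d_f(u,v)=d(f(u),f(v))$. The metric relaxation minimizes $c(\cdot)$ over all metrics on $V$ that extend $d$. The upper bounds in Theorem 4 are due to [FHRT] and [LM].

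For every $m\ge2$, we construct a network with $(m^2+1)^m$ terminals and a metric $d$ on its vertices such that
$$c(d)\le7,\qquad c(d_f)>m/17\quad\text{for every retraction }f. \tag{12}$$
This gives an integrality gap of at least $m/119=\Omega(\log k/\log\log k)$. For intermediate values of $k$, add isolated terminals at distance zero from an existing terminal.

The statement about sparsifiers also follows from (12). If $H$ is a convex combination of contractions onto $T$, then its capacity vector is a demand $D\in P(H)$ with $\langle D,d\rangle>m/17$. By (1), the quality of $H$ is at least $m/119$.

### The edge directions

Let $\omega_1,\dots,\omega_n$ be a $\frac12$-net of the Euclidean unit sphere in $\mathbb R^m$. Define $J:\mathbb R^m\to\mathbb R^n$ by $(Jy)_j=\langle\omega_j,y\rangle$. Then
$$\tfrac12\|y\|_2\le\|Jy\|_\infty\le\|y\|_2.$$
The next lemma is a form of Grothendieck's inequality. Its proof is the standard truncation argument (compare [DJT, Ch. 1]).

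**Lemma 9.** There is a random vector $\xi\in[-1,1]^n$ such that $\|J^{\mathsf T}\nu\|_2\le8\,\mathbb E|\langle\nu,\xi\rangle|$ for all $\nu\in\mathbb R^n$.

*Proof.* We define centered Gaussian vectors $\Gamma_0,\Gamma_1,\dots$ whose coordinates have variance at most $1$. Start with $\Gamma_0=Jg$, where $g$ is a standard Gaussian vector.

Given $\Gamma_j$, let $\xi^{(j)}$ be $\Gamma_j/2$ with each coordinate clipped to $[-1,1]$. Since $(|x|-2)_+\le x^2/8$, each coordinate of the centered vector $\Gamma_j-2\xi^{(j)}$ has variance at most $3/64$. Let $\Gamma_{j+1}$ be a centered Gaussian vector with the covariance of $4(\Gamma_j-2\xi^{(j)})$. Its coordinate variances are again at most $1$.

Fix $\nu$, and let $s_j$ be the standard deviation of $\langle\nu,\Gamma_j\rangle$. Then $s_0=\|J^{\mathsf T}\nu\|_2$ and $s_j\le\|\nu\|_1$. By the triangle inequality and Cauchy–Schwarz,
$$s_j=\sqrt{\pi/2}\;\mathbb E|\langle\nu,\Gamma_j\rangle|\le4\,\mathbb E|\langle\nu,\xi^{(j)}\rangle|+s_{j+1}/2.$$
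Iterating gives $s_0\le4\sum_{j\ge0}2^{-j}\mathbb E|\langle\nu,\xi^{(j)}\rangle|$. Take $\xi=\xi^{(j)}$ with probability $2^{-j-1}$. ∎

### The network

The terminals are the points $Jy$ for $y$ in the grid $\{0,m^{-2},\dots,1\}^m$. For $y\in[0,1]^m$, let $\widehat y$ be a nearest grid point, so that $\|\widehat y-y\|_2\le1/m$. Put $\Omega=(-m-2,m+2)^n$.

Take the following independent random variables:

- $Y$, uniform on $[0,1]^m$;
- $Z$, with a smooth density $\rho$ supported in $[-1/m,1/m]^n$;
- $X'$, uniform on $\Omega$;
- $I$, uniform on $\{1,\dots,n\}$;
- $\xi$, as in Lemma 9.

For $1\le i\le m$ and $b\in\{0,1\}$, let $Y^{i,b}$ be $Y$ with its $i$th coordinate replaced by $b$. Put
$$X=JY+Z,\qquad X^{i,b}=JY^{i,b}+Z.$$
Their densities $\varphi$ and $\varphi^{i,b}$ are smooth and compactly supported in $\Omega$. Since $\varphi(x)=\int_{[0,1]^m}\rho(x-Jy)\,dy$, the fundamental theorem of calculus gives
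$$\partial_{Je_i}\varphi=\varphi^{i,0}-\varphi^{i,1}. \tag{13}$$

For $h\le1/(2m)$, build a network by adding:

- capacity $1/h$ between $[X]$ and $[X+h\xi]$;
- capacity $1/h$ between $[X']$ and $[X'+he_I]$;
- capacity $1$ between $[X^{i,b}]$ and the terminal $J\widehat Y^{i,b}$, for each $i$ and $b$.

Let $d$ be the $\ell_\infty$ distance. Edges of the first two kinds have length at most $h$, and edges of the third kind have length at most $2/m+h$. Thus $c(d)\le2+2m(2/m+h)\le7$.

### Every retraction is expensive

Suppose that along a sequence $h\to0$ there are retractions $f_h$ with $c(d_{f_h})\le m/17$. The maps $u_h=J^{-1}\circ f_h$ take values in a fixed finite subset of Euclidean $\mathbb R^m$. Their total edge cost in the Euclidean norm is at most $2m/17$.

The edges of the second kind give (6), so Lemma 8 applies. Define
$$A=\sum_{i,b}\mathbb E\|u(X^{i,b})-\widehat Y^{i,b}\|_2,\qquad B=\int\varphi\;\mathbb E|\langle\nu,\xi\rangle|\,d\sigma.$$
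By $L^1$ convergence, (8) and Fatou's lemma, $A+B\le2m/17$.

The $i$th coordinate of $\widehat Y^{i,b}$ equals $b$. Hence
$$m\le A+\sum_{i=1}^m\mathbb E\big[u_i(X^{i,1})-u_i(X^{i,0})\big].$$
By (13), integration by parts and (7), the last sum equals
$$\sum_i\int\varphi\,a_i\,\langle\nu,Je_i\rangle\,d\sigma=\int\varphi\,\langle a,J^{\mathsf T}\nu\rangle\,d\sigma\le\int\varphi\,\|J^{\mathsf T}\nu\|_2\,d\sigma\le8B.$$
The final inequality is Lemma 9. Thus $m\le A+8B\le16m/17$, a contradiction. So (12) holds for all sufficiently small $h$. ∎

## 8. What remains open

The size in Theorem 1 is doubly exponential in $k^2$, and we do not know whether it can be made singly exponential. For convex combinations of contractions of bounded size, a gap remains between $\sqrt{\log k/\log\log k}$ and $\log k/\log\log k$. We do not claim that $6/5$ is optimal for six terminals. The proofs of Theorems 2 and 4 use compactness and give no explicit bound on the size of the hard networks.
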